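\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{cite}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Al}{\mathcal{A}_\rho}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\dom}{\mathop{\mathrm{dom}}}
\newcommand{\spec}{\mathop{\mathrm{spec}}}
\newcommand{\tr}{\mathop{\mathrm{tr}}}
\newcommand{\rank}{\mathop{\mathrm{rank}}}
\newcommand{\ran}{\mathop{\mathrm{ran}}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exm}[theorem]{Example}

\begin{document}

\title{Ballistic channels and absolutely continuous spectra for~Bloch electrons at irrational magnetic flux}
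\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional Schr\"odinger operator with an arbitrary bounded periodic
potential and a periodic magnetic field of arbitrary irrational flux.
We show that ballistic motion occurs only along lattice directions:
almost every energy carries finitely many velocities, each with an integer number of channels.
These channels span the whole absolutely continuous subspace, and they are present at almost every
point of the spectrum. In particular, the spectrum has zero Lebesgue measure if and only if
there is no ballistic motion. The same holds for all finite-range lattice models.
As an application we obtain zero measure spectrum for the square graph lattice with spin-orbit coupling.
\end{abstract}

\section*{Introduction}

The behavior of an electron in a planar crystal placed in a magnetic field depends in an essential way
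on the number $\theta$ of flux quanta per cell. For rational $\theta$ Bloch theory applies.
Apart from possible flat bands the spectrum is absolutely continuous, wave packets spread linearly in time,
and their velocities are the gradients of the band functions, cf.~\cite{AKn}. As a rule these velocities
fill a two-dimensional region. For irrational $\theta$ there are no band functions.
Following Hofstadter~\cite{Hof}, one expects a Cantor spectrum, of zero measure for a crystal with
square symmetry and of positive measure when the electron can drift in some direction.

For the Harper model this picture is established. The Cantor structure was proved in~\cite{AJ}, and the
vanishing of the measure in the symmetric case in~\cite{Last,AK}; see \cite{JK,BJK} for another approach and for
the extended Harper model. Br\"uning, Geyler and Pankrashkin~\cite{BGP} transferred these results to the square
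quantum graph, and the hexagonal one was treated in~\cite{BHJ}. For other one-frequency
Schr\"odinger operators one has Avila's global theory~\cite{Av}, the dichotomy between positive
Lyapunov exponent and reducibility to rotations at almost every energy~\cite{AK,AFK}, ballistic transport in the
absolutely continuous regime under suitable hypotheses~\cite{GK},
and the recent theorems of Ge, Jitomirskaya and You on Cantor spectra~\cite{GJY1,GJY2}.
These works start from a scalar difference equation of the second order.

For the operator in $L^2(\RR^2)$, which is the motivation of~\cite{BGP}, the results known to us concern special
potentials in perturbative regimes, see e.g.~\cite{HS,DSS}. For a general potential it seems to have been
unknown whether a spectrum of positive measure must have an absolutely continuous part, and how
the corresponding states move. Classical mechanics offers a hint. The drift follows the level lines of a
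doubly periodic function, and the open ones have rational mean directions. This is the simplest
case of the topological phenomena pointed out by Novikov~\cite{Nov}.

We answer these questions for every bounded periodic potential and every irrational flux, with no smallness,
genericity or Diophantine assumption (theorem~\ref{main}). At almost every energy
the asymptotic velocity has finitely many non-zero values. Each of them is parallel to a lattice vector and
carries the current of an integer number of perfect one-dimensional wires. A state is absolutely continuous if and only if it
is a superposition of such channels, and Lebesgue almost every point of the spectrum has at least two of them.
The measure of the spectrum thus becomes a question about transport, which in lattice models with a narrow cut is settled by a rank computation.
We do not prove the Cantor conjecture itself for the operator in the plane; the last section says what is missing.

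The proof has three parts. The operator is a direct integral of operators on a cylinder, where the channels are
counted by a Landauer formula in the spirit of~\cite{DS}. Irrationality makes this count independent of the
quasimomentum, which gives the quantization. Next, we use a Fuglede--Kadison determinant in place of the
Lyapunov exponent. Our criterion of invertibility (proposition~\ref{p-inv}) is a counterpart of the theorem
of \cite{Av,AJS} that regularity implies domination; its proof adapts the determinant method of~\cite{BG,GS}.
Finally, the slope of the determinant counts the solutions of subexponential growth and is bounded by
the number of channels. This plays the role of Kotani theory~\cite{Ko,KS} and of its versions for center bundles in~\cite{GJY1,GJY2}.

\section{Magnetic Schr\"odinger operator in the plane and on the lattice}

Let $\Gamma=\ZZ\omega_1+\ZZ\omega_2$ be a lattice with a positively oriented basis and the cell $\Omega$.
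In $L^2(\RR^2)$ consider the operator
\begin{equation}\label{H}
H=(-i\nabla-\mathbf A)^2+V,\qquad
\mathbf A(\mathbf x)=\frac{\pi\theta}{|\Omega|}\,(-x_2,x_1)+\mathbf A_p(\mathbf x),
\end{equation}
defined by its quadratic form. Here $V$ and $\mathbf A_p$ are real, bounded and $\Gamma$-periodic.
\emph{Throughout the paper $\theta$ is irrational.}

We treat $H$ together with its lattice analogues, using the trace per cell as in~\cite{BES}.
Let $\hh$ be a separable Hilbert space and $m\wedge n=m_1n_2-m_2n_1$. On $\ell^2(\ZZ^2;\hh)$ put
\[
(S_mf)(n)=e^{i\pi\theta\, m\wedge n}f(n-m),\qquad (W_mf)(n)=e^{-i\pi\theta\, m\wedge n}f(n-m).
\]
Let $\MM$ be the von Neumann algebra of bounded operators commuting with all $S_m$.
Its elements are formal series $A=\sum_m W_m\otimes A_m$, and $\tau(A)=\tr A_0$ is a faithful normal
semifinite trace. We write $L^p$ and $\|\cdot\|_p$ for the spaces and norms defined by $\tau$, and
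$\|\cdot\|_{\rm tr}$, $\|\cdot\|_{\rm HS}$ for the ordinary trace and Hilbert--Schmidt norms.
For $\rho>0$ the condition
\[
\sum_m e^{\rho(|m_1|+|m_2|)}\|A_m\|_{\rm tr}<\infty
\]
defines a Banach $*$-algebra $\Al\subset\MM\cap L^1$. We decrease $\rho$ when necessary without comment.
An operator $T$ is called \emph{admissible} if $T=T^*\in\Al$ for some $\rho$ and $\ker T=0$.
Relabeling $\ZZ^2$ by a matrix from $SL(2,\ZZ)$ preserves all these notions, so any primitive
$\xi\in\ZZ^2$ can be made the first coordinate.

\begin{exm}
If $\dim\hh<\infty$, every self-adjoint finite sum $\sum W_m\otimes T_m$ becomes admissible after adding a
large constant. This covers finite-range tight-binding Hamiltonians on $\ZZ^2$-periodic graphs, with or without spin.
\end{exm}

The magnetic translations $f\mapsto e^{i\pi\theta\,\omega\wedge\mathbf x/|\Omega|}f(\mathbf x-\omega)$, $\omega\in\Gamma$,
commute with $H$. Using them to move every cell back to $\Omega$, we identify $L^2(\RR^2)$ with
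$\ell^2(\ZZ^2;L^2(\Omega))$, and they become the operators $S_m$.
Denote $\mathbf p=2(-i\nabla-\mathbf A)$ and $R=(H+c)^{-1}$.

\begin{prop}\label{p-adm}
For large $c$ the operator $T=-R^2$ is admissible.
\end{prop}

\begin{proof}
We have $\|\mathbf pR\|\to0$ as $c\to\infty$. Hence, for large $c$ and unit vectors $a\in\RR^2$,
\[
R_a:=e^{a\cdot\mathbf x}Re^{-a\cdot\mathbf x}=R\big(1+(ia\cdot\mathbf p-1)R\big)^{-1},\qquad R_a^*=R_{-a},
\]
with a uniformly bounded second factor. By the diamagnetic inequality $\|1_{\Omega+\omega}R\|_{\rm HS}\le C$.
Therefore $\|1_{\Omega+\omega}R_a^21_\Omega\|_{\rm tr}\le C$, and the choice $a=\omega/|\omega|$ gives
$\|1_{\Omega+\omega}R^21_\Omega\|_{\rm tr}\le Ce^{-|\omega|}$.
\end{proof}

\section{Asymptotic velocity}

Let $T$ be admissible, let $N=(N_1,N_2)$ be the multiplication by $n$, and put
$\partial_jT=i[T,N_j]=-i\sum_m m_jW_m\otimes T_m$. Then
\begin{equation}\label{heis}
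e^{itT}N_je^{-itT}=N_j+t\,v_j(t),\qquad v_j(t)=\frac1t\int_0^te^{isT}(\partial_jT)e^{-isT}ds\in\Al .
\end{equation}
Let $\EE$ be the orthogonal projection of $L^2$ onto the elements commuting with $T$.
By von Neumann's ergodic theorem, $v_j(t)\to v_j:=\EE(\partial_jT)$ in $L^2$ as $t\to\pm\infty$.
The norms $\|v_j(t)\|$ and $\|v_j(t)\|_1$ are bounded, so $v_j\in\MM\cap L^1$ and the convergence is also strong.
By \eqref{heis}, $e^{itT}N_je^{-itT}/t\to v_j$ in the strong resolvent sense. In particular $T,v_1,v_2$ commute.
We call $v=(v_1,v_2)$ the \emph{asymptotic velocity}. Note that
\begin{equation}\label{Qv}
\tau(Qv_j)=\tau(Q\,\partial_jT)\quad\text{for all $Q\in\MM$ commuting with $T$.}
\end{equation}
This is clear for $Q\in L^2$. In general one replaces $Q$ by $Q\,1_{\{|T|>\beta\}}$ and lets $\beta\downarrow0$.

\begin{prop}\label{p-vel}
Let $H$ be given by \eqref{H} and let $v$ be the asymptotic velocity of $T=-R^2$. As $t\to\pm\infty$, the components of
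$e^{itH}\mathbf xe^{-itH}/t$ converge in the strong resolvent sense to those of
$\mathbf v:=\frac12(H+c)^3(v_1\omega_1+v_2\omega_2)$.
\end{prop}

\begin{proof}
We have $\mathbf x=N_1\omega_1+N_2\omega_2+\mathbf y$ with $\mathbf y\in\MM$, and $\EE[T,\mathbf y]=0$.
Furthermore, $i[T,\mathbf x]=R\mathbf pR^2+R^2\mathbf pR$, where $R\in L^2$, and $\EE$ commutes with multiplication by $R$ on either side.
Hence $v_1\omega_1+v_2\omega_2=2R\,\EE(\mathbf pR^2)$, that is, $\mathbf vR^2=\EE(\mathbf pR^2)$.
The flows of $H$ and $T$ have the same fixed elements, so the time averages of $\mathbf pR^2$ under the flow of $H$
converge strongly to $\mathbf vR^2$. On $\mathcal D=\dom H^2\cap\dom|\mathbf x|$ one has the usual formula
$e^{itH}\mathbf xe^{-itH}=\mathbf x+\int_0^te^{isH}\mathbf pe^{-isH}ds$, cf.~\cite{RS}.
Thus $e^{itH}\mathbf xe^{-itH}/t\to\mathbf v$ on $\mathcal D$.
The set $\mathcal D$ contains $R^2f$ for all compactly supported $f$, so it is a core for $H^2$.
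It is also a core for the components of $\mathbf v$, which are $H^2$-bounded and commute with $H$.
\end{proof}

\section{Reduction to a problem on the cylinder}

From now on $T$ is a fixed admissible operator.
Multiplication by $e^{i\pi\theta n_1n_2}$, followed by the Fourier transform in $n_2$, represents each $A\in\MM$ as a direct integral
of operators $A(k)$ on $\ell^2(\ZZ;\hh)$, $k\in\RR/2\pi\ZZ$. For $A\in\Al$ their blocks are
\begin{equation}\label{fib}
A(k)(x,y)=\sum_{j\in\ZZ}e^{ij(k+\pi\theta(x+y))}A_{(x-y,j)},\qquad x,y\in\ZZ,
\end{equation}
and in general
\begin{equation}\label{cov}
A(k)(x+1,y+1)=A(k+2\pi\theta)(x,y),\qquad \tau(A)=\int\tr A(k)(0,0)\,\frac{dk}{2\pi}.
\end{equation}
Let $K$ be the projection onto the sites $x\ge1$. The current $J(k)=i[T(k),K]$ is of trace class and
is continuous in $k$ in the trace norm. Its blocks are $iT(k)(x,y)(1_{y\ge1}-1_{x\ge1})$, and
\begin{equation}\label{cut}
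\sum_y(1_{y\ge1}-1_{y+d\ge1})=-d .
\end{equation}
Together with \eqref{Qv} and \eqref{cov} this gives, for $Q\in\MM$ commuting with $T$,
\begin{equation}\label{cur}
\tau(Qv_1)=\int\tr\big(Q(k)J(k)\big)\,\frac{dk}{2\pi}.
\end{equation}

We need a known fact (see \cite{Voi}): if a bounded self-adjoint operator $A$ has purely singular spectrum, $X$ is bounded
and $[A,X]$ is of trace class, then $\tr[A,X]=0$. Indeed, take the first $p$ vectors $e_i$ of an orthonormal basis.
All but $p^{-2}$ of their spectral measures is carried by disjoint intervals $I_j$ of equal length and of total length at most $p^{-2}$.
The projection $R_p$ onto the span of the vectors $1_{I_j}(A)e_i$ satisfies $\|[A,R_p]\|_{\rm tr}\le2/p$, and $R_p\to1$ strongly.
Hence $\tr[A,X]=\lim\tr([R_p,A]X)=0$.

\begin{prop}\label{p-land}
Let $P\in\MM$ be a projection commuting with $T$, and let $P\le1_{\{v_1>0\}}$. There is an integrable integer-valued function
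$\nu_P\ge0$ such that, for all bounded Borel functions $f$,
\begin{equation}\label{land}
\tau\big(f(T)Pv_1\big)=\frac1{2\pi}\int f(E)\nu_P(E)\,dE .
\end{equation}
For almost every $k$ it is the multiplicity function of the absolutely continuous part of $T(k)$ on $\ran P(k)$.
The same holds with $-v_1$ in place of $v_1$.
\end{prop}

\begin{proof}
Choose $t_j\to\infty$ such that $v_1(\pm t_j)(k)\to v_1(k)$ strongly for almost every $k$, and fix such a $k$.
By \eqref{heis}, the distribution of $N_1/(\pm t_j)$ in the state $e^{\mp it_jT(k)}\psi$ converges weakly to the spectral measure of $v_1(k)$ in the state $\psi$.
For $\psi\in\ran P(k)$ this measure is carried by $(0,\infty)$. Consequently
\begin{equation}\label{flux}
\int_{-t_j}^{t_j}\big\langle e^{-isT(k)}\psi,J(k)e^{-isT(k)}\psi\big\rangle\,ds
=\|Ke^{-it_jT(k)}\psi\|^2-\|Ke^{it_jT(k)}\psi\|^2\to\|\psi\|^2 .
\end{equation}
Write the absolutely continuous subspace of $T(k)$ in $\ran P(k)$ as $\int^\oplus\kk(E)\,dE$, and let $\phi(E)$
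represent the projection of a vector $\phi$ onto it. To a self-adjoint trace class operator
$X=\sum\lambda_i\langle\phi_i,\cdot\rangle\phi_i$ assign $X(E)=\sum\lambda_i\langle\phi_i(E),\cdot\rangle\phi_i(E)$.
If $\psi$ lies in this subspace and $\|\psi(E)\|$ is bounded, Plancherel's theorem gives
\[
\int_\RR\big\langle e^{-isT(k)}\psi,Xe^{-isT(k)}\psi\big\rangle\,ds=2\pi\int\langle\psi(E),X(E)\psi(E)\rangle\,dE,
\]
with absolute convergence. So $X\mapsto X(E)$ is well defined almost everywhere, linear and order preserving.
Comparison with \eqref{flux} shows that
\begin{equation}\label{shell}
2\pi J(k)(E)=1\ \text{ on }\kk(E)\ \text{ for almost every }E .
\end{equation}
Let $P_s$ be the projection onto the singular subspace in $\ran P(k)$. It contributes nothing to the current, as the fact
above, with $X=f(T(k))P_sKP_s$, shows. Therefore
\[
\tr\big(f(T(k))P(k)J(k)\big)=\frac1{2\pi}\int f(E)\dim\kk(E)\,dE .
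\]
By \eqref{cov} the right-hand side does not change when $k$ is replaced by $k+2\pi\theta$. Since $\theta$ is irrational, it is
constant almost everywhere. Taking $f(E)=E^p$, $p=0,1,\dots$, we see that $\dim\kk(E)$ is the same function of $E$ for almost all $k$.
It remains to use \eqref{cur}. The proof for $-v_1$ is the same.
\end{proof}

\begin{prop}\label{p-chan}
For almost every $E$ there are a finite, possibly empty, set $\mathcal C(E)\subset\RR^2\setminus\{0\}$ and, for each
$w\in\mathcal C(E)$, a vector $\gamma(E,w)\in\ZZ^2$ which is a positive multiple of $w$, such that
$\sum_w\gamma(E,w)=0$ and
\begin{equation}\label{chan}
\tau\big(\phi(T,v)\big)=\frac1{2\pi}\int\sum_{w\in\mathcal C(E)}\frac{|\gamma(E,w)|}{|w|}\,\phi(E,w)\,dE
\end{equation}
for every Borel function $\phi\ge0$ with $\phi(E,0)\equiv0$.
\end{prop}

\begin{proof}
Let $\sigma(D)=\tau(1_D(T,v))$ for $D\subset\RR\times\RR^2$. Apply proposition~\ref{p-land} in both coordinates to the projections
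$1_S(v)1_{\{\pm v_j>0\}}$, where $S\subset\RR^2$ is a Borel set. For $S=\RR^2$ we see that the finite measure $|w|\,d\sigma$ has
an absolutely continuous projection to the $E$-axis. Hence $2\pi|w|\,d\sigma=d\sigma_E(w)\,dE$ with finite measures $\sigma_E$ on
$\RR^2\setminus\{0\}$. For general $S$ we get
\[
\int_S\frac w{|w|}\,d\sigma_E(w)\in\ZZ^2\quad\text{for almost every }E.
\]
For almost every $E$ this holds for all $S$ in a countable generating algebra, and then for all Borel sets.
A finite signed measure with integer values is carried by finitely many points. So $\sigma_E$ has a finite support $\mathcal C(E)$,
and \eqref{chan} holds with $\gamma(E,w)=\sigma_E(\{w\})\,w/|w|$. Finally,
$\tau(T^pv_j)=\tau(\partial_j(T^{p+1}))/(p+1)=0$ for all $p\ge0$, so $\sum_w\gamma(E,w)=0$.
\end{proof}

We call the elements of $\mathcal C(E)$ \emph{channels} and put
\[
\nu_\xi(E)=\frac12\sum_{w\in\mathcal C(E)}|\xi\cdot\gamma(E,w)|,\qquad \xi\in\ZZ^2 .
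\]
Thus $\nu_{e_1}=\nu_P$ for each of the two projections $P=1_{\{\pm v_1>0\}}$.
The next estimate uses the familiar idea that weak links destroy absolutely continuous spectrum~\cite{SS,JK}.

\begin{prop}\label{p-neck}
If $KT(k_0)(1-K)$ has finite rank $d$ for some real $k_0$, then $\nu_{e_1}\le d$ almost everywhere.
\end{prop}

\begin{proof}
The form of $J(k_0)$ vanishes on the kernel of $KT(k_0)(1-K)$, so the positive part $J_+$ of $J(k_0)$ has rank at most $d$.
We have $J(k)\le J_++D$ with $D=|J(k)-J(k_0)|$. Use \eqref{shell} for $P=1_{\{v_1>0\}}$. It shows that the form of $2\pi D(E)$ is at least $1$
on the kernel of $J_+(E)$, which has codimension at most $d$. Hence
$\int(\nu_{e_1}-d)_+\,dE\le2\pi\|J(k)-J(k_0)\|_{\rm tr}$ for almost every $k$. Let $k\to k_0$.
\end{proof}

\section{Determinants}

For $g\in1+(\MM\cap L^1)$ let $\Delta(g)=\tau(\log|g|)\in[-\infty,\infty)$ be the logarithm of the Fuglede--Kadison determinant.
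We use the following facts from~\cite{Br}.
\begin{itemize}
\item $\Delta(gh)=\Delta(g)+\Delta(h)$ and $\Delta(g^*)=\Delta(g)$.
\item $\Delta$ is subharmonic along holomorphic families. Along a smooth path of invertible elements,
$\frac d{ds}\Delta(g_s)=\Re\tau(g_s^{-1}\dot g_s)$.
\item $\Delta(1-A)=\int\log|1-\lambda|\,d\mu(\lambda)$ for a positive measure $\mu$ on $\spec A\setminus\{0\}$.
In particular, $\Delta(g)\le0$ if $\spec g$ lies in the closed unit disc.
\end{itemize}
For vectors $a$ we now write $|a|=\max(|a_1|,|a_2|)$. If $A\in\CC+\Al$ and $|\Re a|<\rho$, put
\[
A^a=e^{a\cdot N}Ae^{-a\cdot N}=\sum_m e^{a\cdot m}\,W_m\otimes A_m .
\]
This map is multiplicative, and $(A^a)^*=(A^*)^{-a}$ for real $a$. The function $\Delta(g^a)$ is plurisubharmonic and does not depend on
$\Im a$, so it is convex in $a\in\RR^2$ or identically $-\infty$. Denote by $A_L(k)$ the compression of $A(k)$ to the sites $1,\dots,L$.

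\begin{prop}\label{p-sz}
Let $\varphi(s)=s\psi(s)$ with $\psi$ continuous. Then $L^{-1}\tr\varphi(A_L(k))\to\tau(\varphi(A))$ as $L\to\infty$,
uniformly in real $k$ and in $A=A^*$ from a bounded subset of $\Al$.
\end{prop}

\begin{proof}
Since $\|A_L(k)\|_{\rm tr}\le CL$, we may assume that $\psi$ is a polynomial. The blocks of $A(k)$ joining $\{1,\dots,L\}$ to its complement
have bounded total trace norm, so $A_L(k)^p-(A^p)_L(k)$ is bounded in the trace norm. It remains to consider $\varphi(s)=s$.
This case follows from \eqref{fib}, because $L^{-1}\sum_{x=1}^Le^{2\pi ij\theta x}\to0$ for $j\ne0$.
\end{proof}

\begin{prop}\label{p-inv}
Put $\varepsilon=10^{-4}$. Let $g\in1+\Al$, $g\ge0$, and $\Delta(g)>-\infty$. Assume that for some $0<r<\min(\rho,1)$
\[
\Delta(g^a)\le\Delta(g)+\varepsilon r\quad\text{for all real $a$ with }|a|\le r .
\]
Then $g$ is invertible.
\end{prop}

\begin{proof}
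Let $D_L(k)=\det g_L(k)$ be the Fredholm determinant, holomorphic for $|\Im k|<\rho$.

\emph{Upper bounds.} For $0<\kappa<1$ put $\varphi_\kappa(s)=\frac12\log\max(s,\kappa^2)$.
The functions $a\mapsto\tau\varphi_\kappa(|g^a|^2)$ are continuous and decrease to $\Delta(g^a)$ as $\kappa\downarrow0$.
By compactness one of them is less than $\Delta(g)+2\varepsilon r$ on the square $|a|\le r$. Fix this $\kappa$.
For $G=(g^a)_L(k)$, consideration of the singular values shows that $|\det G|$ and, if $G$ is invertible, $|\det G|\,\|G^{-1}\|$ do not exceed
$\kappa^{-1}\exp\tr\varphi_\kappa(G^*G)$. We have $G^*G\le(|g^a|^2)_L(k)$ and $\varphi_\kappa$ is increasing, so proposition~\ref{p-sz} applies.
Note that $G(x,y)=e^{a_1(x-y)}g(k-ia_2)(x,y)$. With $M=3\varepsilon rL$ we obtain, for large $L$,
\begin{align}
|D_L(k)|&\le e^{L\Delta(g)+M}, && |\Im k|\le r,\label{up1}\\
|D_L(k)|\,\|g_L(k)^{-1}(x,y)\|&\le e^{L\Delta(g)+M-r|x-y|}, && k\in\RR,\ D_L(k)\neq0.\label{up2}
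\end{align}

\emph{A lower bound.} Put $g_\delta=\delta+(1-\delta)g$. Jensen's inequality gives
$\log\det(g_\delta)_L(k)\ge\tr(\log g_\delta)_L(k)$. The average of the right-hand side over $k$ is
$L\tau(\log g_\delta)\ge L(1-\delta)\Delta(g)$. Letting $\delta\to0$ we find a real $k_0$ with $D_L(k_0)\ge e^{L\Delta(g)}$.

\emph{A good phase on every orbit.} Let $L=3q$, where $q$ is a large denominator of a convergent of $\theta$.
The function $f(\zeta)=D_L(k_0+r\zeta)/D_L(k_0)$ satisfies $f(0)=1$ and $|f|\le e^M$ in the unit disc.
By Jensen's formula it has at most $2M$ zeros $\zeta_i$ in $|\zeta|<1/2$. Divide $f$ by the corresponding Blaschke product for this
smaller disc and apply Harnack's inequality. This gives
\[
\log|f(\zeta)|\ge-2M-\sum_i\log\frac1{|\zeta-\zeta_i|},\qquad|\zeta|\le1/4 .
\]
Let $k$ be real. The points $k+2\pi j\theta$, $0\le j<q$, are $\pi/q$-separated modulo $2\pi$, and they lie within $2\pi/q$ of the points of a regular $q$-gon.
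Those within $r/4$ of $k_0$ correspond to $p$ points $\zeta\in[-1/4,1/4]$, which are separated by $s=\pi/(rq)$, and $p\ge1/(8s)$.
Discard the points at a distance less than $s/2$ from some $\zeta_i$. There are at most $2M\le p/2$ of them.
For each $i$, the sum of $\log(1/|\zeta-\zeta_i|)$ over the remaining points is at most
$2\sum_{l\ge1}\log^+(2/(ls))\le4/s\le32p$. Hence $\log|f(\zeta)|\ge-130M$ at one of them.
As $131M\le rq/4$, it follows from \eqref{up2} that for some $0\le j<q$
\begin{equation}\label{good}
\|g_L(k+2\pi j\theta)^{-1}(x,y)\|\le e^{rq/4-r|x-y|}.
\end{equation}

\emph{Patching.} By \eqref{cov} and \eqref{good}, for each real $k$ and each site $x$ there is an interval $\Lambda$ of length $3q$,
containing the $q$-neighborhood of $x$, on which the compression of $g(k)$ has an inverse $G_\Lambda$ obeying the bound \eqref{good}.
If $\phi=g(k)\psi$, then
\[
\psi(x)=\sum_{y\in\Lambda}G_\Lambda(x,y)\phi(y)-\sum_{y\in\Lambda,\,y'\notin\Lambda}G_\Lambda(x,y)\,g(k)(y,y')\,\psi(y').
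\]
Since $\rho>r$, the last sum is bounded by $Ce^{rq/4}\sum_{|y'-x|>q}e^{-r|x-y'|}\|\psi(y')\|$ with $C$ independent of $q$ and $k$.
Young's inequality yields $\|\psi\|\le C_q\|\phi\|+Ce^{-3rq/4}\|\psi\|$. For large $q$ the self-adjoint operators $g(k)$ are
therefore bounded below uniformly in $k$.
\end{proof}

\section{Solutions of subexponential growth}

For $z\ne0$ put $F(z,a)=\Delta(1-T^a/z)$. The function $F(\cdot,0)$ is finite almost everywhere on $\RR$, being
subharmonic off the origin. If $E$ is real and $F(E,0)$ is finite, then $F(E,\cdot)$ is even, convex and finite. The limit
\[
\Phi(E,b)=\lim_{r\downarrow0}\frac{F(E,rb)-F(E,0)}r\ \ge0
\]
is then monotone, locally uniform and convex in $b$. We call such an energy \emph{$\xi$-regular} if $T^{r\xi}-E$ is invertible
for all small $r>0$.

\begin{prop}\label{p-reg}
If $F(E,0)$ is finite, then $E$ is $\xi$-regular for some primitive $\xi\in\ZZ^2$.
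\end{prop}

\begin{proof}
Let $b_0\ne0$ be a point of differentiability of $\Phi(E,\cdot)$. For a small $\delta>0$ this function differs from an affine one by at most
$\varepsilon\delta/8$ on the square $|b-b_0|\le2\delta$. Take a rational $b\neq0$ with $|b-b_0|\le\delta$. For all small $r$,
\[
F(E,rb+a)+F(E,rb-a)-2F(E,rb)\le\varepsilon\delta r,\qquad|a|\le\delta r .
\]
Put $h=1-T^{rb}/E$. Both $g=h^*h$ and $g=hh^*$ satisfy $\Delta(g^a)=F(E,rb+a)+F(E,rb-a)$.
They are invertible by proposition~\ref{p-inv}, and so is $h$.
\end{proof}

In the next two propositions $\xi=e_1$, and we write $T^r$ for $T^{re_1}$.

\begin{prop}\label{p-sol}
Let $E$ be $e_1$-regular and $k\in\RR$. Let $\mathcal S$ be the space of solutions of $(T(k)-E)\psi=0$
such that $\|\psi(x)\|=O(e^{r|x|})$ for every $r>0$.
\begin{enumerate}
\item[(A)] The dimension $d$ of $\mathcal S$ equals $2\Phi(E,e_1)$. If $d=0$, then $E\notin\spec T$.
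\item[(B)] Let the maps $\Psi(x):\CC^d\to\hh$ define a basis of $\mathcal S$. There is a $d\times d$ matrix $\mathcal K$ with the following property.
For every $B\in1+\Al$ and finitely supported $\psi$ one has $B(k)\psi=\mathcal G(T(k)-E)\psi$, where, for some $r_0>0$,
\begin{equation}\label{volt}
\mathcal G(x,y)=(B(k)\Psi)(x)\,\mathcal K\,\Psi(y)^*\,1_{x<y}+O(e^{-r_0|x-y|}).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Choose $r_0<\rho$ such that $T^r-E$ is invertible for $0<|r|\le r_0$; negative $r$ are obtained by taking adjoints.
The kernel $e^{-r(x-y)}(T^r(k)-E)^{-1}(x,y)$ is holomorphic in $r$ and independent of $\Im r$. Hence it equals a fixed kernel $G_+$
for $r>0$ and a fixed kernel $G_-=G_+^*$ for $r<0$. Uniformly in $k$,
\[
\|G_\pm(x,y)\|\le C_re^{\mp r(x-y)},\qquad0<r\le r_0 .
\]
The columns of $\Pi=G_+-G_-$ belong to $\mathcal S$, and so does $\Pi\phi$ for exponentially decaying $\phi$.

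Let $\psi\in\mathcal S$. The vector $\phi=[T(k),K]\psi$ decays exponentially, and $T(k)-E$ maps both $K\psi$ and $(K-1)\psi$ to $\phi$.
Invertibility in the weighted spaces gives $K\psi=G_-\phi$ and $(K-1)\psi=G_+\phi$. Hence $\psi=-\Pi[T(k),K]\psi$.
On the space of sequences with $e^{-r_0|x|}\psi\in\ell^2$, the operator $-\Pi[T(k),K]$ is thus an idempotent of trace class with the range $\mathcal S$. Therefore
\[
d=-\sum_{x,y}\tr\big(\Pi(y,x)T(k)(x,y)\big)(1_{y\ge1}-1_{x\ge1}).
\]
This integer is continuous in $k$, hence constant. Average over $k$ and use \eqref{cov} and \eqref{cut}. The result is
\[
d=\Big[\tau\big((T^s-E)^{-1}\partial_sT^s\big)\Big]_{s=-r}^{s=r}=2\,\partial_rF(E,re_1),\qquad0<r<r_0 ,
\]
where the second equality follows by taking real parts. Letting $r\downarrow0$ we get $d=2\Phi(E,e_1)$.
If $d=0$, then $G_+=G_-$ decays exponentially on both sides, uniformly in $k$, and inverts $T(k)-E$. This proves (A).

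The columns of $\Pi$ lie in $\mathcal S$ and $\Pi^*=-\Pi$, so $\Pi(x,y)=\Psi(x)\mathcal K\Psi(y)^*$ for some $\mathcal K$.
Take $\mathcal G=B(k)G_+$. This kernel decays for $x\ge y$, while $\mathcal G-B(k)\Pi=B(k)G_-$ decays for $x<y$. This proves (B).
\end{proof}

\begin{prop}\label{p-slope}
One has $\Phi(E,e_1)\le\nu_{e_1}(E)$ for almost every $E$.
\end{prop}

\begin{proof}
Fix $t>0$ and put $Y=\int_0^t(1-s/t)e^{isT}(\partial_1T)e^{-isT}ds$, so that $v_1(t)=\partial_1T+i[T,Y]$.
Since $T^r=T+ir\,\partial_1T+O(r^2)$, we have
\[
e^{rY}T^re^{-rY}=T+X,\qquad X=irv_1(t)+O(r^2)
\]
in the norm of $\MM\cap L^1$, and $F(z,re_1)=\Delta(1-(T+X)/z)$.

We compare $X$ with the dissipative operator $X_+=\Re X+i|\Im X|$. Let $z=E-i\eta$ with $\eta>0$, and put
$C=(|\Im X|-\Im X)^{1/2}$ and $G=(T+X_+-z)^{-1}$. Then $T+X-z=(1-iC^2G)(T+X_+-z)$ and
\[
|1-iCGC|^2=1-CG^*\big(2|\Im X|+2\eta-C^2\big)GC\le1 .
\]
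The operators $C^2G$ and $CGC$ have the same non-zero spectrum, so $\Delta(1-iC^2G)\le0$. Consequently
\begin{equation}\label{diss}
F(z,re_1)-F(z,0)\le\int_0^1\Re\tau\big(X_+(T+sX_+-z)^{-1}\big)\,ds .
\end{equation}
Let $0\le f\in C_c^\infty(\RR\setminus\{0\})$ and $\hat f(u)=\int f(E)e^{-iuE}dE$. The semigroup $e^{iu(T+sX_+)}$, $u\ge0$, consists of
contractions and differs from $e^{iuT}$ by at most $u\|X_+\|$. Hence
\begin{align*}
\int f(E)(T+sX_+-z)^{-1}dE&=-i\int_0^\infty\hat f(u)e^{-u\eta}e^{iu(T+sX_+)}du\\
&=\tilde f(T)-i\pi f(T)+O(r+\eta)
\end{align*}
in norm, where $\tilde f$ is real and bounded. Integrate \eqref{diss} against $f$ and let $\eta\downarrow0$. The left-hand side is continuous in $\eta$
by the Riesz representation of subharmonic functions. As $\Re X=O(r^2)$, we obtain
\[
r\int f(E)\Phi(E,e_1)\,dE\le\int f(E)\big(F(E,re_1)-F(E,0)\big)dE\le\pi\tau\big(f(T)|\Im X|\big)+O(r^2).
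\]
Divide by $r$, let $r\downarrow0$, and then let $t\to\infty$. We have $|\Im X|/r\to|v_1(t)|$ in norm, $|v_1(t)|\to|v_1|$ strongly, and $f(T)\in L^1$.
Therefore $\int f\,\Phi(\cdot,e_1)\le\pi\tau(f(T)|v_1|)=\int f\nu_{e_1}$, by \eqref{chan}.
\end{proof}

\section{Spectral analysis}

It remains to show that the states of zero velocity cannot contribute to the absolutely continuous spectrum.

\begin{prop}\label{p-slow}
The measure $S\mapsto\tau\big(1_S(T)1_{\{v=0\}}\big)$ is singular.
\end{prop}

\begin{proof}
Put $P_0=1_{\{v_1=0\}}$, $\mathcal N_0(S)=\tau(1_S(T)P_0)$, and fix $\beta>0$.
By proposition~\ref{p-reg} and relabeling, it suffices to show that $\mathcal N_0'(E)=0$ at almost every $e_1$-regular $E$ with $|E|>\beta$.

\emph{Approximation of $P_0$.} The projection $Q_\beta=1_{\{|T|>\beta\}}$ has finite trace.
For $c>\|\partial_1T\|^2$ the operators $(1-v_1(t)^2/c)^p$ converge strongly to $P_0$ as $t\to\infty$ and then $p\to\infty$.
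So there are self-adjoint $B_l\in1+\Al$ with $\|(B_l-P_0)Q_\beta\|_2\le4^{-l}$. The measures
\[
\mu_l(S)=\|(1-B_l)P_0Q_\beta1_S(T)\|_2^2
\]
have mass at most $16^{-l}$. Hence $\mu_l'(E)\to0$ almost everywhere as $l\to\infty$.

\emph{Generalized eigenfunctions.} Fix a phase $k$ for which proposition~\ref{p-land} holds with $P=1_{\{\pm v_1>0\}}$, and for which
$L^{-1}\tr A_L(k)\to\tau(A)$ when $A=Q_\beta$ or $A=B_l(1-P_0)Q_\beta B_l$. By Birkhoff's theorem almost every $k$ will do.
We omit $k$ from the notation for fibers of $T$ and $B_l$.
The absolutely continuous subspace of $T$ in $\ran(1-P_0(k))$ is a direct integral of spaces $\kk(E)$ of dimension $2\nu_{e_1}(E)$.
The restriction of $T$ to vectors supported at one site is a Hilbert--Schmidt operator. Hence the vector $h\in\hh$ placed at the site $x$
is represented by $\Psi(E,x)^*h$, where
\[
\Psi(E,x):\kk(E)\to\hh,\qquad\sup_x\int E^2\|\Psi(E,x)\|_{\rm HS}^2\,dE<\infty .
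\]
For almost every $E$ we then have $\|\Psi(E,x)\|=O(1+|x|)$ and $(T-E)\Psi(E,\cdot)=0$. Moreover $\Psi(E,\cdot)$ is injective, because the vectors
supported at single sites are total. By propositions~\ref{p-sol}(A) and~\ref{p-slope}, for almost every regular $E$
the map $\Psi(E,\cdot)$ defines a \emph{basis} of $\mathcal S$. Put
\[
m_l(E,x)=4^l\|(B_l\Psi)(E,x)\|_{\rm HS}^2+4^{-l}\|\Psi(E,x)\|_{\rm HS}^2,\qquad
\bar m_l(E)=\liminf_{L\to\infty}\frac1L\sum_{x=1}^Lm_l(E,x).
\]
Fatou's lemma gives $\int_{|E|>\beta}\bar m_l\,dE\le4^{-l}(1+\tau(Q_\beta))$. Hence $\bar m_l(E)\to0$ for almost every $E$ with $|E|>\beta$.

Fix a regular $E$ at which all the above holds and at which $\mathcal N_0$ and all $\mu_l$ are differentiable.
We may assume that $d=\dim\mathcal S>0$ and $\mathcal K\ne0$, since otherwise $E\notin\spec T$.
Fix $l$, write $B=B_l$, and let $I=[E-\eta,E+\eta]$ with a small $\eta>0$.

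\emph{Counting from below.} Put $Z=\eta^{-2}(T-E)^2+16(1-B)^2$ and $Q=P_01_I(T)$ in $\MM$. Since $1_{\{Z<4\}}\ge1-Z/4$,
\[
\tau(1_{\{Z<4\}})\ge\tau(Q)-\tfrac14\tau(QZQ)\ge\tfrac34\mathcal N_0(I)-4\mu_l(I).
\]
Apply proposition~\ref{p-sz} to $Z-E^2/\eta^2$. It provides a space $\mathcal E$ of vectors supported in $[\sqrt L,L-\sqrt L]$, with
\begin{equation}\label{low}
\dim\mathcal E\ge\big(\tfrac34\mathcal N_0(I)-4\mu_l(I)-o(1)\big)L\qquad(L\to\infty),
\end{equation}
on which $\|(T-E)\psi\|\le2\eta\|\psi\|$ and $\|B\psi\|\ge\frac12\|\psi\|$.

\emph{Counting from above.} Let $\psi\in\mathcal E$ and $\phi=(T-E)\psi$. Outside $[1,L]$ the vectors $\phi$ and $B\psi$ are exponentially small
in the distance to the support of $\psi$, while the kernel \eqref{volt} is polynomially bounded. Therefore
\[
\|B\psi\|\le\|\mathcal V\phi\|+C\|\phi\|+o(1)\|\psi\|,
\]
where $\mathcal V$ is the first term of \eqref{volt} restricted to $1\le x,y\le L$, and $C$ does not depend on $L$ or $\eta$.
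Put $\lambda=(4\eta\|\mathcal K\|)^{-1}$. Going from left to right, split $[1,L]$ into at most $1+2\lambda^{-1}\sum_{x=1}^Lm_l(E,x)$ intervals,
each of which is a single site or satisfies $\sum m_l(E,x)\le\lambda$.
The block diagonal part of $\mathcal V$ has norm at most $\|\mathcal K\|\lambda/2=1/(8\eta)$. The remaining part $\mathcal V'$ is a sum of operators of rank at most $d$,
one for each interval containing $y$. If $\mathcal V'\phi=0$, then
$\frac12\|\psi\|\le(\frac14+2C\eta+o(1))\|\psi\|$, so $\psi=0$ for small $\eta$ and large $L$. Thus
\[
\dim\mathcal E\le\rank\mathcal V'\le d+8d\|\mathcal K\|\,\eta\sum_{x=1}^Lm_l(E,x).
\]
Compare this with \eqref{low}, let $L\to\infty$, divide by $2\eta$ and let $\eta\to0$. We get
$\frac34\mathcal N_0'(E)\le4\mu_l'(E)+4d\|\mathcal K\|\bar m_l(E)$, and the right-hand side tends to zero as $l\to\infty$.
\end{proof}

The results obtained so far combine into our main theorem. In the lattice case we understand $\Gamma=\ZZ^2$, $\mathbf x=N$ and $\mathbf v=v$.

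\begin{theorem}\label{main}
Let $\theta$ be irrational. Let $H$ be the operator \eqref{H} with arbitrary bounded periodic $V$ and $\mathbf A_p$, or any admissible operator.
The asymptotic velocity $\mathbf v=\lim e^{itH}\mathbf xe^{-itH}/t$ exists in the strong resolvent sense, and the following holds.
\begin{enumerate}
\item[(A)] For almost every $E$ there is a finite set $\mathcal C(E)$ of non-zero velocities, and each $w\in\mathcal C(E)$ has a positive multiple
$\gamma(E,w)\in\Gamma$, such that $\sum_w\gamma(E,w)=0$ and \eqref{chan} is valid for $(H,\mathbf v)$.
\item[(B)] For every initial state, the distribution of $\mathbf x/t$ at time $t$ converges weakly, as $t\to\infty$, to a measure carried by the
lattice lines $\RR\gamma$, $\gamma\in\Gamma$.
\item[(C)] The set $\mathcal C(E)$ contains at least two channels for Lebesgue almost every $E\in\spec H$.
\item[(D)] The absolutely continuous subspace of $H$ is the orthogonal complement of $\ker\mathbf v$. The derivative of the integrated density of states per cell
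equals $\frac1{2\pi}\sum_{w\in\mathcal C(E)}|\gamma(E,w)|/|w|$ almost everywhere.
\end{enumerate}
\end{theorem}

\begin{proof}
For the operator \eqref{H}, propositions~\ref{p-adm} and~\ref{p-vel} give an admissible $T=g(H)$, where $g(E)=-(E+c)^{-2}$ and
$v_1\omega_1+v_2\omega_2=g'(H)\mathbf v$. All four assertions are preserved by this change of variables, so we may assume that $H=T$.

(A) This is proposition~\ref{p-chan}.

(B) The distributions converge to the spectral measure of $v$. By \eqref{chan}, the spectral projection of $v$ for the complement of the
lattice lines has trace zero. It vanishes because $\tau$ is faithful.

(C) By proposition~\ref{p-reg}, almost every $E$ is $\xi$-regular for one of countably many $\xi$. If $\mathcal C(E)$ is empty, then $\nu_\xi(E)=0$.
Outside a null set, propositions~\ref{p-slope} and~\ref{p-sol}(A) then show that $E\notin\spec T$.
A single channel is impossible since $\sum_w\gamma(E,w)=0$.

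(D) If $S$ is a null set, \eqref{chan} and faithfulness give $1_S(T)1_{\{v\ne0\}}=0$. So $(\ker v)^\perp$ lies in the absolutely continuous subspace.
By proposition~\ref{p-slow} there is a null set $S$ with $1_{\RR\setminus S}(T)1_{\{v=0\}}=0$, so $\ker v$ lies in the singular subspace.
The formula for the density follows from the same two facts.
\end{proof}

We draw consequences for two questions:
\begin{itemize}
\item When does the spectrum have zero measure?
\item Which symmetric lattices share this property with the isotropic square graph of~\cite{BGP}?
\end{itemize}

\begin{corol}
Let $H$ be as in theorem~\ref{main}. For a Borel set $S\subset\RR$ the following are equivalent: $S\cap\spec H$ has zero Lebesgue measure;
the spectrum of $H$ in $S$ is purely singular; all states in $\ran1_S(H)$ have zero asymptotic velocity. Moreover,
\[
|S\cap\spec H|\le\frac\pi\ell\,\tau\big(1_S(H)|\mathbf v|\big),
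\]
where $\ell$ is the length of a shortest non-zero vector of $\Gamma$.
\end{corol}

\begin{proof}
By (A) and (C), $2\pi\tau(1_S(H)|\mathbf v|)=\int_S\sum_w|\gamma(E,w)|\,dE\ge2\ell\,|S\cap\spec H|$.
So the third condition implies the first one, which trivially implies the second. The second implies the third by (D).
\end{proof}

Suppose that a unitary or antiunitary operator $\mathcal R$ commutes with $T$ and that $\mathcal RN\mathcal R^{-1}-gN$ is bounded for some $g\in GL(2,\ZZ)$.
We then say that $T$ has the symmetry $g$. In this case $\mathcal Rv\mathcal R^{-1}=\pm gv$, with the minus sign for antiunitary $\mathcal R$.
A ray $\Lambda$ contains a channel for a positive measure set of $E\in S$ exactly when $1_S(T)1_\Lambda(v)\ne0$.
Hence, for almost every $E$, the set of directions of the channels is invariant under $\pm g$.
We say that $T$ has a \emph{simple cut in the direction $\xi$} if, after making $\xi$ the first coordinate, $KT(k)(1-K)$ has rank at most one for some real $k$.

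\begin{corol}\label{c-sym}
The spectrum has zero Lebesgue measure in each of the following cases.
\begin{enumerate}
\item[(A)] $T$ is admissible, has a unitary symmetry of order six, and has a simple cut in some direction.
\item[(B)] $T$ is admissible, has the rotation by a right angle as a unitary symmetry, and has a simple cut in the direction $(1,1)$.
\item[(C)] $M=W_{e_1}\otimes U_1+W_{-e_1}\otimes U_1^*+W_{e_2}\otimes U_2+W_{-e_2}\otimes U_2^*$, where $U_1,U_2\in SU(2)$ and $\tr U_1=\tr U_2$.
Here the spectrum is a Cantor set and is purely singular continuous.
\end{enumerate}
\end{corol}

\begin{proof}
By theorem~\ref{main}(C) it suffices to exclude channels. A simple cut gives $\nu_\xi\le1$ by proposition~\ref{p-neck}.

(A) One channel produces six with different directions. At most two of these are orthogonal to $\xi$, so $\nu_\xi\ge2$.

(B) One channel in the primitive direction $\gamma$ produces four, and $\nu_{(1,1)}\ge|\gamma_1+\gamma_2|+|\gamma_1-\gamma_2|\ge2$.

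(C) By \eqref{fib}, the couplings across the cuts in the directions $(1,1)$ and $(1,-1)$ are
$U_1+e^{i(k+\pi\theta)}U_2$ and $U_1+e^{-i(k+\pi\theta)}U_2^*$. Each of them is singular for some real $k$, so both cuts are simple.
Since $|\gamma_1+\gamma_2|+|\gamma_1-\gamma_2|\ge2$ for $\gamma\ne0$, the only possible systems of channels are the pairs $\pm e_1$ and $\pm e_2$, one pair at a time.
The traces being equal, some element of $SU(2)$ exchanges $U_1$ and $U_2$ by conjugation. Complex conjugation is also an inner automorphism of $SU(2)$.
So there is $u\in SU(2)$ for which $(\mathcal Rf)(n_1,n_2)=u\overline{f(n_2,n_1)}$ commutes with $M$. This symmetry exchanges the two pairs, and neither can occur.
Finally, an eigenprojection $P$ of $M$ has $\rank P(k)\le4$, because $M(k)$ defines a second order recurrence in $\CC^2$.
Hence $L\tau(P)\le4$ for all $L$, and $P=0$. Thus there are no eigenvalues and no isolated points.
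\end{proof}

\begin{rem}
For scalar $U_j$ the two diagonal couplings vanish at suitable phases, and one recovers the theorem of~\cite{Last,AK}.
Item (A) covers the triangular lattice with Rashba coupling, where the coupling between adjacent rows is again a combination of two unitary matrices.
Item (C) applies to the square quantum graph of~\cite{BGP} with $\beta=1$. Let the wave functions take values in $\CC^2$, and add to the magnetic
potentials on the horizontal and vertical edges constant traceless Hermitian matrices $\mathcal A_1$, $\mathcal A_2$ of equal norms. This includes the Rashba and
Dresselhaus interactions. In the computation of the Krein function in~\cite[sections 2 and 4]{BGP} the hopping phases are then merely multiplied by
$U_j=e^{il\mathcal A_j}$. Off the Dirichlet eigenvalues the spectrum is therefore the preimage of $\spec M$ under a non-constant entire function.
It has zero measure for every edge potential, every coupling constant and every irrational flux.
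\end{rem}

\section{Concluding remarks}

Theorem~\ref{main} does not show that the spectrum of \eqref{H} is nowhere dense. This is false for non-constant potentials depending on one variable,
where the channels are the drift bands along the other one, and for genuinely two-dimensional potentials it remains a conjecture. What the theorem shows
is that an interval in the spectrum can only be filled by perfectly conducting channels with rational directions.

Likewise, if \eqref{H} is invariant under a rotation of order $3$, $4$ or $6$, then its spectrum has zero measure unless
non-parallel channels cross without scattering on a set of energies of positive measure. For admissible operators this can happen, as the direct sum
of $W_{e_1}+W_{-e_1}$ and $W_{e_2}+W_{-e_2}$ shows. We expect that it never happens for the scalar operator \eqref{H}, but we have no proof.
Our method also gives no finer information on the singular part of the spectrum, which may contain eigenvalues such as the Landau levels.

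\end{document}
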